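# A polygonal trap for a parallel beam of light

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a parallel beam of light that enters a plane room with mirror walls through a window. Rooms with curved walls are known to be able to keep such a beam forever. We prove that a simple polygon can do so as well.

## 1. Introduction

Let a parallel beam of light fall on a window in the wall of a plane room. The rays are reflected from the walls by the billiard law, and a ray that comes back to the window is lost. The room is a *trap* for the beam if no ray comes back.

Traps with curved walls are well known [Pe, Ta]. They use the focal properties of conics to make the beam narrower and narrower. A flat mirror cannot narrow a parallel beam; it can only cut it or move it rigidly. Whether a *polygonal* trap for a parallel beam exists is left open in Tabachnikov's book [Ta].

We prove that *there is a simple polygon that traps a parallel beam of positive width*.

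The polygon contains a system of mirrors with the following property. It cuts the beam into strips and sends each strip into a much thinner copy of the system itself. All these copies are formed by long trajectories among the same finitely many mirrors. The number of mirrors is very large, and we do not estimate it.

Section 2 introduces *circuits*, a combinatorial model of mirror systems. Earlier work is reviewed in section 3. Section 4 contains the theorem, its proof and some open questions.

## 2. Notation and definitions

**Definition.**

**D₁.** A simple polygon with a segment $I$ (the *window*) on one of its sides *traps a parallel beam* if no billiard trajectory starting from $I$ perpendicularly to it meets $I$ again. Trajectories stop at vertices. This happens to at most countably many rays of the beam.

**D₂.** A *circuit* is a finite directed graph with vertices of three kinds.

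- A *plain* vertex has at most one incoming and at most one outgoing edge.
- A *fork* has one incoming edge and two outgoing edges, marked $+$ and $-$ at this vertex.
- A *join* has one outgoing edge and two incoming edges, marked $+$ and $-$ at this vertex.

One plain vertex without incoming edges is the *entrance*. One plain vertex without outgoing edges may be designated as the *exit*. Each edge $e$ has two real *labels*, the *tilt* $c_e$ and the *bend* $b_e$.

**D₃.** A *run with edge length* $\ell$ from $(y_0,s_0)$ is a path $e_1,e_2,\dots$ starting at the entrance, together with *heights* $y_t$ and *slopes* $s_t$ given by
$$\sigma_t=s_{t-1}+c_{e_t},\qquad y_t=y_{t-1}+\ell\sin\sigma_t,\qquad s_t=s_{t-1}+b_{e_t}.\tag{1}$$
Whenever the path leaves a fork or enters a join, it must use the edge $+$ if the height at that vertex is nonnegative, and the edge $-$ otherwise. The *range* of the run is the supremum of $|y_t|/\ell$, $|s_t|$, $|\sigma_t|$.

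**D₄.** A *linear run* is defined in the same way, with $\ell=1$ and $\sigma_t$ in place of $\sin\sigma_t$. An $S\to S'$ *track* is a linear run from $(0,S)$ that reaches the exit with height $0$ and slope $S'$. Its *margin* is the least value of $|y_t|$ at forks and joins. It is *balanced* if the multiset $\{\sigma_t\}$ is symmetric about $0$.

The initial data determine a run, up to the moment of stopping. Changing $\ell$ only rescales the heights. Geometrically, an edge is a thin tube of length $\ell$, the height is the signed distance from a vertex to the ray, and $\sigma_t$ is the angle between the ray and the axis of the tube.

We use the following operations on circuits.

- $\lambda Z$ is the circuit $Z$ with all labels multiplied by $\lambda>0$.
- The *mirror image* $\bar Z$ has all labels negated and all marks exchanged.
- $Z\cdot Z'$ is obtained by identifying the exit of $Z$ with the entrance of $Z'$.
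- $Z[K]$ is obtained by replacing each edge $e$ of $Z$ with a copy of $K$, adding $c_e$ to all tilts of the copy and $b_e$ to the bend of its last edge.

When describing linear runs we allow a vertex to have a *threshold* $h$, that is, to test $y\ge h$. This is shorthand for subtracting $h$ from the tilts of its incoming edges and adding $h$ to the tilts of its outgoing edges.

## 3. Problems of trapping light

1\. *Curved mirrors.* Connett [Co] asked whether light can be trapped, and Peirone [Pe] showed that it can; see also [DMMP]. A trap for a parallel beam made of two confocal parabolas is described in [BFG]. By the Poincaré recurrence theorem, no open set of rays can be trapped. The possible dimensions of trapped families in $\mathbb R^n$ are studied in [OM].

2\. *Flat mirrors and individual rays.* O'Rourke and Petrovici [OP] considered rays among finitely many disjoint segment mirrors. Mitchell, Simon and Zhao [MSZ] showed that any finite number of rays from a point can be trapped aperiodically.

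3\. *Flat mirrors and beams.* The billiard flow is ergodic in a generic polygon [KMS] and, by a recent preprint [OA], in every irrational triangle. Ergodicity does not decide the fate of a parallel beam, which has measure zero in the phase space. For rational polygons, however, there is a standard obstruction.

**Proposition 1.** *A polygon whose angles are rational multiples of $\pi$ does not trap a parallel beam.*

*Proof.* The rays of the beam take finitely many directions. On the boundary vectors with these directions, the billiard map preserves the finite measure given by the width of a beam. The initial beam has positive measure, so almost all its rays return to the window. ∎

So the rays in a polygonal trap must take infinitely many directions.

Our proof uses several known ideas. Systems that simulate themselves come from Gács [Ga] and from Durand, Romashchenko and Shen [DRS]. Erasing intermediate results by running a computation backwards is due to Bennett [Be], and computation by optical systems goes back to Reif, Tygar and Yoshida [RTY]. Following a device by its mirror image to cancel a displacement is a variant of the doubling of Aleksenko and Plakhov [AP]. The map in Lemma 4 is a section of the flow on the infinite staircase [HHW].

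## 4. The polygonal trap

**Theorem 1.** *There exists a simple polygon that traps a parallel beam.*

In particular, the billiard flow of this polygon, restricted to one of its invariant surfaces, has a wandering set of positive area.

The proof has five parts. Part (a) turns circuits into polygons. Part (b) reduces the theorem to two propositions, which are proved in (c)–(e).

### (a) From circuits to mirrors

**Lemma 1.** *Let $U$ be a circuit and $\delta,W>0$. Suppose that for all small $\varepsilon$ and all $|y|\le\varepsilon\delta$, the circuit $\varepsilon U$ has an infinite run with edge length $1$ from $(y,0)$, of range at most $\varepsilon W$. Then some simple polygon traps a parallel beam.*

*Proof.* We represent each edge by a broken line, its *axis*, first for $\varepsilon=0$. Place the entrance, the forks and the joins at distinct interior points of the top side of a unit square.

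At a fork $v$, the incoming axis arrives vertically from the bottom side. The axis $+$ turns at $v$ and goes down and to the left, to the bottom side. The axis $-$ continues a short distance above $v$, then turns and goes down and to the right, to the bottom side.

At a join, use the same picture reflected in the vertical line, with directions reversed. The axis leaving the entrance goes vertically down. Put the other plain vertices at the midpoints of distinct horizontal chords, with their axes along these chords.

Connect the initial and final pieces of each axis by chords of the square with ends on its left, right and bottom sides. We require that:

- all turning points are distinct;
- each axis has an even number of turns, counting a turn at a fork or a join with the axis marked $+$ there;
- all axes have the same length $\ell$.

An extra turn on the bottom side changes the parity. A long zigzag between the left and right sides can be adjusted continuously to give any sufficiently large length. Hence these requirements can be met.

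At each turning point put a short mirror perpendicular to the bisector of the angle there. At a fork or a join keep only the half of this mirror that lies to the left of the unmarked axis, with respect to its direction. No other part of any axis meets the mirrors.

For small $\varepsilon$, rotate the pieces adjacent to the vertices so that, after unfolding, the axis turns through $\varepsilon(c_e-b_e-c_{e'})$ between consecutive edges $e,e'$. At a fork or a join only the two marked axes need to be rotated. At the entrance, rotate the axis of the first edge $e$ through $-\varepsilon c_e$. Restore the lengths by moving one point of each zigzag, and readjust the mirrors at the ordinary turning points.

Let $y$ be the distance from a vertex to a ray, taken positive when the ray passes on the left. Unfolding an axis, which involves an even number of reflections, gives exactly the rule (1) for $\varepsilon U$. At a fork, the rays with $y>0$ hit the half mirror and those with $y<0$ miss it. A join is a fork in reversed time.

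Thus the given runs, rescaled by $\ell$, are trajectories that stay within $O(\varepsilon)$ of the axes. The only exceptions are the countably many that have height $0$ at a fork or a join, and so hit the end of a mirror.

Finally, the back of every mirror can be reached from outside the square without crossing an axis. Take a large rectangle around the square. Remove from it disjoint thin polygonal stalks leading from its boundary to the backs of the mirrors, avoiding the vertical line above the entrance. At a fork or a join, let the stalk have a small angle at $v$, so that it stays to the left of the passing rays. What remains is a simple polygon. Its window is the segment of length $2\ell\varepsilon\delta$ above the entrance. ∎

### (b) Reduction to two propositions

A balanced track acts on nearby rays exactly as a single long edge does.

**Lemma 2.** *Let $K$ have a balanced $S\to S$ track with $n$ edges, margin at least $m>0$ and range at most $W$. Put $\Lambda=\sum_t\cos\varepsilon\sigma_t$. For all small $\varepsilon$ the following holds for every circuit $Z$. A run of $Z$ with edge length $\ell\Lambda$ and range at most $\varepsilon m/(4n)$ lifts to a run of $Z[\varepsilon K]$ with edge length $\ell$ and range at most $\varepsilon(W+m)$. At the vertices of $Z$ the heights are unchanged and the slopes are increased by $\varepsilon S$.*

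*Proof.* Consider an edge of the run with initial height $y$ and angle $\sigma$, and follow the path of the track in the corresponding copy of $\varepsilon K$. After $t$ edges the height is $y+\ell\sum_{u\le t}\sin(\sigma+\varepsilon\sigma_u)$. This differs from $\ell\varepsilon$ times the height of the track by at most $\ell(\varepsilon m/2+O(\varepsilon^3))$. So all sign conditions hold, and so does the bound on the range. By symmetry,
$$\sum_{u\le n}\sin(\sigma+\varepsilon\sigma_u)=\Lambda\sin\sigma .\qquad∎$$

From now on $C$ denotes absolute constants. The integer $Q$ is large compared with the parameters $k$ and $d$, and $\varepsilon$ is small compared with everything else.

Let $\theta\in(\frac1Q,\frac1{Q-1})$ be a root of $x^d-Qx+1$. The *cost* of a number $\sum_{i=0}^{d-1}a_i\theta^i$, $a_i\in\mathbb Z$, is the least value of $\sum|a_i|$ over such representations. Numbers of cost at most $Q^4$ are called *simple*. The greedy expansion and the identity $\theta^{d+i}=Q\theta^{i+1}-\theta^i$ give two facts.

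- **(A)** Every number in $[-1,1]$ is within $\theta^{d-1}$ of a number of cost at most $dQ$.
- **(B)** For $0\le j\le 2d-2$, the cost of $\theta^j$ is at most $Q+1$.

The first proposition distributes a beam among many tracks of one circuit. Each part becomes very thin compared with the margin of its track.

**Proposition 2.** *Let $k\ge1$, $d=20k+20$, and let $Q$ be large. There are numbers $\delta\in(0,1)$, $\rho\in[Q^{-6},1]$ and circuits $D,G$, with simple labels and at most $Q^7$ edges each, such that the following holds for small $\varepsilon$.*

*If $|y|\le\varepsilon\delta$, the run of $\varepsilon D$ with edge length $1$ from $(y,0)$ has range at most $\varepsilon$ and reaches the exit at some $(y',\varepsilon S)$. Moreover, $G$ has a balanced $S\to S$ track, with $n$ edges, such that*
$$\text{range}\le\tfrac12,\qquad \text{margin}\ge n\rho^{k+1},\qquad n\rho^{k+1}\le\tfrac12,\qquad |y'|\le\tfrac12\,\varepsilon\delta\, n\rho^kQ^{-k/5}.$$
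*These tracks belong to a finite set independent of $\varepsilon$.*

The second proposition gives a circuit that simulates a circuit built from itself. It is essential that the exponent $A$ does not depend on $d$.

**Proposition 3.** *There is an absolute positive integer $A$ with the following property. Let $d>A$, let $Q$ be large, and let $\lambda=\theta^t$ with $A\le t<d$. Let $D,G$ be circuits with exits, with simple labels and at most $Q^7$ edges each. Then there is a circuit $U$ such that, with*
$$H=D\cdot(\lambda U)[G],$$
*for every small $\varepsilon$ there is $\Lambda\ge1$ for which the following holds. If $\varepsilon H$ has a run with edge length $\Lambda$ from $(y,0)$, with $j$ edges and range at most $\varepsilon$, then $\varepsilon U$ has a run with edge length $1$ from $(y,0)$, with at least $j$ edges and range at most $\varepsilon Q^A$.*

*Proof of Theorem 1.* Take $k=5(A+8)$ and apply Proposition 2. Choose $\lambda=\theta^t$ with
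$$\rho^kQ^{-k/5}\le\lambda\le\tfrac14\rho^{k+1}Q^{-A}.\tag{2}$$
This is possible because the ratio of the two bounds exceeds $Q$. We have $A\le t\le 8k<d$. Let $U$ be given by Proposition 3.

Fix $\varepsilon_0$ so small that for $\varepsilon\le\varepsilon_0$ both propositions apply, and Lemma 2 applies to all the tracks of $G$ in Proposition 2, with $\Lambda_G:=\sum\cos\varepsilon\sigma_t\ge n/2$. We prove by induction on $j$:

*for all $\varepsilon\le\varepsilon_0$, $\ell>0$ and $|y|\le\ell\varepsilon\delta$, the circuit $\varepsilon U$ has a run with edge length $\ell$ from $(y,0)$, with at least $j$ edges and range at most $\varepsilon Q^A$.*

The case $j=0$ is trivial. For the inductive step we may take $\ell=1$.

Start a run of $\varepsilon H$ with edge length $\Lambda$ from $(y,0)$. Since $\Lambda\ge1$, it passes through $\varepsilon D$ and arrives at some $(y',\varepsilon S)$. By the left inequality in (2), $|y'|\le\Lambda\Lambda_G\cdot\lambda\varepsilon\delta$.

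Apply the inductive hypothesis with $\lambda\varepsilon$ in place of $\varepsilon$. It gives a run of $\lambda\varepsilon U$ with edge length $\Lambda\Lambda_G$ from $(y',0)$, with at least $j$ edges. By the right inequality in (2), its range is at most $\varepsilon\rho^{k+1}/4$.

Lemma 2, with $m=n\rho^{k+1}$, lifts it to a run of $\varepsilon\big((\lambda U)[G]\big)$ from $(y',\varepsilon S)$, of range at most $\varepsilon$. So $\varepsilon H$ has a run from $(y,0)$ with at least $j+1$ edges and range at most $\varepsilon$. Proposition 3 completes the step.

Since the initial data determine a run, these runs are initial parts of one infinite run. Now apply Lemma 1. ∎

### (c) A small circuit with many tracks

We use the following *bounce of speed* $j$, where $j$ is a positive integer. Let a linear run start at $(0,j)$ and pass $2j+1$ edges of tilt $0$, the first $2j$ of which have bend $-1$. Its angles are $j,j-1,\dots,-j$ and its heights are
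$$y_t=t(2j+1-t)/2.\tag{3}$$
Thus $y_1=y_{2j}=j$, $y_{2j+1}=0$, and $y_t\ge2j-1$ for $1<t<2j$. If $J$ is large and $J\le j\le1.1J$, the threshold $3J/2$ separates $t=1$ and $t=2j$ from the times between them, with margin $0.4J$. Consequently, the bounce can be performed on a short cycle, entered through a join and left through a fork with this threshold.

**Lemma 3.** *For every large multiple $J$ of $30$ there is a circuit $T$ with $O(1)$ edges, tilts $O(J^2)$ and integer bends $O(J)$, which has a $0\to0$ track with $\Theta(J^2)$ edges, range $O(J^2)$ and margin at least $\sqrt J/2$.*

*Proof.* Put $J'=1.1J$. Take two cycles of length three. The first consists of a join, an *upper fork* and a fork. The second consists of a join, an *upper join* and a fork. The first and last vertices of each cycle have threshold $3J/2$. Each cycle uses the marks $+$ at these two vertices and the mark $-$ at its upper vertex.

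Together with an entering and a leaving edge, each cycle performs bounces whose speeds are multiples of $3$ in $[J,J']$. The upper vertex is visited at the times $t\equiv2 \pmod 3$.

Choose $u\equiv1\pmod3$ in $[\sqrt J/2,\sqrt J]$. Let the threshold of both upper vertices be the mean of $y_{J'-u}$ and $y_{J'-u-3}$, computed from (3) with $j=J'$. These two heights differ by $3u+6$, and both are within $J$ of the maximum $J'(J'+1)/2$. The maximum of a bounce of speed at most $J'-3$ is smaller by at least $3J'-3$. So only the bounce of speed $J'$ exceeds the threshold, and all margins are at least $\sqrt J/2$.

Connect the leaving edge of each cycle to the entering edge of the other. Give the leaving edge of the first cycle the bend $J+J'-3$, and that of the second the bend $J+J'$. Then a bounce of speed $j<J'$ on the first cycle is followed by one of speed $J+J'-3-j$ on the second, and then by one of speed $j+3$ on the first.

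An edge from the entrance leads to the input $+$ of the upper join. Choose its labels to produce the state at time $J'+1+u$ of the bounce of speed $J'$. The run finishes this bounce, and its speeds on the first cycle are then $J,J+3,\dots,J'$. It leaves the last bounce through the upper fork at time $J'-u$. One more edge restores the height and the slope to $0$ and leads to the exit. ∎

**Lemma 4.** *For large $Q$ there are a circuit $P$ with at most $(\log Q)^C$ edges, a set $\Sigma$ of $M\le Q^2$ slopes, and numbers $L\le Q^3$, $m\in[Q^{-2},1]$ with*
$$Mm\ge40\,Q^{1/5},\tag{4}$$
*such that for each $S\in\Sigma$ there is an $S\to S$ track with between $L$ and $2L$ edges, margin at least $m$ and range at most $1$. All labels are at most $1$ in absolute value. All bends have the form $a\kappa$ with $a\in\mathbb Z$, $|a|\le Q$, for a single $\kappa\in(0,1]$.*

*Proof.* Let $q=2q'\in[Q/2,Q]$ with $q'$ prime, and let $\alpha=p/q\in(0,1)$ be in lowest terms. Define
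$$z_0=0,\qquad n_t=\lfloor z_{t-1}+\alpha\rfloor,\qquad z_t=z_{t-1}+\alpha-2n_t.$$
Put $\chi_u=\lfloor u\alpha\rfloor-\lfloor(u-1)\alpha\rfloor$. Then $z_t=\{t\alpha\}-n_t$ and $n_t=\sum_{u=1}^t(-1)^{t-u}\chi_u$.

We have $\chi_1=0$ and $\chi_u=\chi_{q+1-u}$ for $2\le u\le q-1$. Since $q$ is even, $n_{q-1}=0$, and therefore
$$z_{q-1}+\alpha=1.$$

Next we bound $n_t$ for $t\le q$. Write $\chi_u=\alpha-\{u\alpha\}+\{(u-1)\alpha\}$, and expand the function $v\mapsto\{v/q\}$ on $\mathbb Z/q$ in characters. Summing the geometric progressions gives
$$|n_t|\le C+C\sum_{h=1}^{q-1}\frac1{\min(h,q-h)}\,\min\Big(q,\ \frac1{\|hp/q+1/2\|}\Big),$$
where $\|\cdot\|$ is the distance to $\mathbb Z$.

The term $h=q'$ is bounded. For every other $h$, the map $p\mapsto hp$ on $\mathbb Z/q$ is at most two-to-one. So the mean of the right side over all residues $p$ is $O(\log^2Q)$.

Hence, for some integer $Y=O(\log^2Q)$, at least half of the $q'-1$ admissible numerators satisfy $|n_t|\le Y$ for all $t\le q$. Keep only these fractions. By Chebyshev's estimates for primes, their total number is $M\ge Q^2/(C\log Q)$.

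We now build a *sorter* with two inputs and two outputs, called outer and inner. Put $\eta=1/(2Q)$. The sorter is to act as follows.

| input | interval of heights | shift | output |
|---|---|---|---|
| outer | $(-\eta,\eta)$ | $0$ | inner |
| inner | $(n+\eta,\ n+1-\eta)$, $-Y\le n\le Y$ | $-2n$ | inner |
| inner | $(1-\eta,1+\eta)$ | $-1$ | outer |

The intervals at each input are disjoint, and so are their images at each output. So we can separate them by a chain of forks, shift each by one tilted edge, and collect the images by a chain of joins. All bends are $0$. Add edges with zero labels so that every route has the same number $\Delta=O(Y)$ of edges.

Take $T$ from Lemma 3 with $J=\Theta(\sqrt{Q\Delta})$, so that its track has $R\ge4Q\Delta$ edges. Multiply its labels by $4(Y+3)/\sqrt J$, making the margin at least $2(Y+3)$. Connect the inner output to the inner input through this circuit. The outer input and output are the entrance and the exit.

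To the fraction $p/q$ assign the slope
$$S=\frac{p}{q(R+\Delta)+\Delta}.$$
We claim that the linear run from $(0,S)$ follows the sequence $z_t$.

During the passage through the sorter that comes after $t\le q$ passages through $T$, the height accumulated from the slope $S$ differs from $t\alpha$ by at most $\Delta/R\le\eta/2$. The ideal heights lie in $q^{-1}\mathbb Z$, at distance at least $\eta$ from the ends of their intervals. So the sorter acts as in the table, with margin at least $\eta/2$. Inside $T$, the heights differ from those of its track by at most $Y+3$, so that track is followed.

After $q$ rounds the run exits with slope $S$. The height accumulated from $S$ is then exactly $p=q\alpha$, so the final height is $0$.

Different fractions give different slopes, because the slope determines the track, hence $q$, hence $p$. The ranges and labels are $O(YJ^{3/2})\le Q^{3/4}(\log Q)^C$. Divide all labels and slopes by this bound. The margins become at least $m=Q^{-7/4}(\log Q)^{-C}$, which gives (4). ∎

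### (d) Proof of Proposition 2

*Reversing a slope.* Different slopes in $\Sigma$ have different paths, since the path determines $S$ through the equation $\sum\sigma_t=0$.

Let $P_{\rm in}$ be the tree of initial segments of these $M$ paths, and $P_{\rm out}$ the tree of their final segments, with the inherited labels. The branching vertices are forks in $P_{\rm in}$ and joins in $P_{\rm out}$, with the inherited marks. All other vertices are plain. Each tree has one leaf for each $S\in\Sigma$.

Glue each leaf $S$ of $P_{\rm in}$ to the corresponding leaf of $\bar P_{\rm out}$, and add $-2S$ to the bend of the edge entering it. The resulting circuit $P^*$ has an $S\to-S$ track for each $S\in\Sigma$. This track has the same length as the $S\to S$ track of $P\cdot P$, margin at least $m$ and range at most $1$.

*Nesting.* Put $\rho=m/(40L)$. Then $\rho\ge Q^{-6}$, and $ML\rho\ge Q^{1/5}$ by (4). Let $E_0=E_0^*$ be a single edge with zero labels, and put
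$$E_i=\big(\rho^i(P\cdot P)\big)[E_{i-1}].$$
Define $E_i^*$ as $(\rho^iP^*)[E_{i-1}]$, except that the last edge is replaced with $E_{i-1}^*$.

Choose $S_1,\dots,S_k\in\Sigma$ and put $S^{(i)}=\sum_{j\le i}\rho^jS_j$. Nesting the paths of the tracks gives a path in $E_i$ with slopes $S^{(i)}\to S^{(i)}$ and a path in $E_i^*$ with slopes $S^{(i)}\to-S^{(i)}$. They have the same number $\nu_i$ of edges, where $\nu_0=1$ and $2L\le\nu_i/\nu_{i-1}\le4L$.

Put $\tau_j=\rho^j\nu_{j-1}$, so that $\tau_{j+1}\le m\tau_j/10$. The height along either path is a sum of $i$ terms. The $j$th term is $\tau_j$ times the linearly interpolated height of a track of $P\cdot P$ or $P^*$.

At a fork or a join coming from layer $j$, the earlier terms vanish. The $j$th term has the correct sign and absolute value at least $m\tau_j$, and the later terms total at most $2\tau_{j+1}$. So both paths are tracks, with margin at least $8\tau_{i+1}$ and range at most $2\rho$.

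*Distributing the beam.* Put $\delta=\rho^2$ and $a_i=\delta(ML)^{1-i}$. Then $a_i\le\rho^{i+1}$.

The circuit $D_i$ begins with a chain of *cutting forks* that divides $[-a_i,a_i]$ into $M$ equal parts, indexed by $S\in\Sigma$. For each part, one edge moves its midpoint to $0$, has bend $\rho^iS$, and leads to the leaf $S$ of $\rho^iP_{\rm out}$. Put
$$D=D_1[E_0]\cdot D_2[E_1]\cdots D_k[E_{k-1}].$$

Suppose that a linear run reaches the $i$th factor with slope $S^{(i-1)}$ and with $|y|\le a_i\nu_{i-1}$. This is at most $\tau_{i+1}$, well within the margins above. So the cutting forks select some $S_i$, the run follows the corresponding nested path, and it leaves the factor with slope $S^{(i)}$ and
$$|y|\le a_i\nu_{i-1}/M\le\tfrac12\,a_{i+1}\nu_i.\tag{5}$$

The trees have at most $2Q^5$ edges, and $E_i$ has at most $(\log Q)^{Ck}$. Hence $D$ and $E_k^*$ have at most $Q^6$ edges.

*Rounding.* Replace every tilt of $D$ and $E_k^*$ by its approximation from (A). Each bend is an integer combination of at most $2k$ of the numbers $\rho^j\kappa$ and $\rho^jS$, with coefficients at most $Q$ in absolute value. Approximate each of these numbers once by (A), and keep the coefficients. All labels are now simple.

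The coefficients of $\kappa$ sum to zero along every track of $P$. Therefore, if $\tilde S$ is the sum of the rounded numbers $\rho^jS_j$, the total bend is *exactly* $\tilde S$ along the path in $D$, and *exactly* $-2\tilde S$ along the path in $E_k^*$.

These paths have at most $Q^{5k}$ edges. So rounding changes the heights and slopes along them by at most $Q^{10k+4}\theta^{d-1}$. This is negligible compared with $a_{k+1}\ge Q^{-5k-12}$, and hence compared with all the margins. For small $\varepsilon$, so is the error caused by replacing $\sigma$ with $\varepsilon^{-1}\sin\varepsilon\sigma$.

The cutting forks have no margin, and the errors may send a ray to a neighbouring part. Such a ray lies within the error of that part, and the spare factor $\frac12$ in (5) absorbs this. Thus every run of $\varepsilon D$ in question has range at most $\varepsilon$ and reaches the exit at some $(y',\varepsilon\tilde S)$ with
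$$|y'|\le\varepsilon a_{k+1}\nu_k\le\varepsilon\delta\,\nu_k\rho^kQ^{-k/5}.$$

*Doubling.* Using the rounded labels, put $G=E_k^*\cdot\overline{E_k^*}$. The linear run from $(0,\tilde S)$ reaches the middle with a negligible height and with slope exactly $-\tilde S$. It then follows the mirror image of its first half, with all angles negated.

So it is a balanced $\tilde S\to\tilde S$ track with $n=2\nu_k$ edges. Its range is at most $\frac12$. Its margin is at least $2\tau_{k+1}=n\rho^{k+1}$, and this number is at most $\frac12$. ∎

### (e) Proof of Proposition 3

Put $g=Q^{40}$ and $N=g^6$. We construct a circuit $U$ depending on a *tape* $w\in\{0,1\}^N$, and choose the tape in the last step.

All numbers to be rounded below are bounded by $Q^C$, with $C$ independent of $A$ and $d$. Take $A$ larger than $C$. By (A), such a number is within $1$ of $\theta^{-A}$ times a number of cost at most $dQ$. *Rounding* now means this replacement.

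**Step 1: reducing the labels.** Call a circuit *elementary* if all its tilts are $0$, all its bends lie in $B=\{0,\pm1,\pm\theta,\dots,\pm\theta^{d-1}\}$, and the edges entering forks and joins have bend $0$.

Let $H$ be a circuit with at most $Q^8$ different pairs of labels $(c,b)$, all labels having cost at most $2Q^4$. For each pair choose a walk in $\mathbb R$ from $-c$ through $0$ to $b-c$, with at most $6Q^4$ steps, all from $B$. Let $\Omega$ be the set of the points of these walks and their negatives.

Add to each walk a closed detour from $0$ that visits all of $\Omega$. Then insert zero steps so that every walk visits every point of $\Omega$ the same number $\nu$ of times. We can take $|\Omega|\le Q^{13}$ and $\nu\le Q^{14}$.

If $\omega_1,\dots,\omega_n$ is the walk for $(c,b)$, replace each edge having these labels by a chain of $n=\nu|\Omega|$ edges. Their tilts are $0$, and their bends are $\omega_2-\omega_1,\dots,\omega_n-\omega_{n-1},0$. This gives an elementary circuit $X$.

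In $\varepsilon X$ the chain adds $\varepsilon b$ to the slope, and it adds to the height
$$\ell\sum_t\sin(s+\varepsilon c+\varepsilon\omega_t)=\ell\Lambda_1\sin(s+\varepsilon c),\qquad\Lambda_1=\nu\sum_{\omega\in\Omega}\cos\varepsilon\omega\ge1.$$
So a run of $\varepsilon H$ with edge length $\ell\Lambda_1$ and range at most $\varepsilon$ lifts to a run of $\varepsilon X$ with edge length $\ell$ and range at most $\varepsilon g$.

**Step 2: counters.** A *counter circuit* has, in addition, counters $x_1,\dots,x_r\in\{0,\dots,N-1\}$, initially zero. An edge may change one counter by $\pm1$ at its end.

A fork or a join may test $x_i>h$ instead of $y\ge0$, where $h$ belongs to a list of $p$ half-integers in $(0,N)$. The two edges leaving such a fork must have equal tilts. The edge length is a function $\ell(x)$ of the counters at the beginning of the edge. In our application $r$ and $p$ are absolute constants.

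*Claim. A counter circuit $V$ can be converted to an ordinary circuit $U$ with the following property. For small $\varepsilon$ there is a function $\ell(x)\ge1$, with $\max\ell/\min\ell\le1+N^{-4}$, such that runs of $\varepsilon V$ with edge lengths $\ell(x)$ and range at most $\varepsilon Q^C$ lift to runs of $\varepsilon U$ with edge length $1$ and range at most $\varepsilon Q^{C'}$. Here $C'$ depends only on $C,r,p$.*

To prove this we store the counters in the slope. Put $J=N^6$. Let $B_J$ be the circuit that performs a bounce on a cycle of length two, consisting of a join and a fork with threshold $3J/2$; its last edge has bend $0$. Let $F$ be the concatenation of:

1. for each $h$ in the list, two edges with tilts $-h$ and $+h$, in this order, and bends $0$;
2. $B_J$, with $J$ added to all tilts;
3. $\bar B_{2J}$;
4. $B_J$, with $-J$ added to all tilts.

Start a linear run at $(0,x)$, where $x\in\{0,\dots,N-1\}$. The first part adds $2px$ to the height, which is negligible compared with $J$. The three bounces have speeds $J+x$, $2J+x$, $J+x$, and the slope changes as follows:
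$$x\ \to\ -x-2J\ \to\ x+2J\ \to\ -x.$$
Hence $F\cdot\bar F$ has a balanced $x\to x$ track with $16J+12x+4p+6$ edges, range $O(J^2)$ and margin at least $J/4$.

Any pair from the first part may be placed first without changing the multiset of angles. The height after the first edge is then $x-h$, which has absolute value at least $\frac12$.

Let $\varepsilon W$, with $W\ge1$, bound the range of the runs to be lifted. Take an integer power $\kappa$ of $\theta$ between $WJ^2$ and $QWJ^2$. Round the tilts of $\kappa F$, and let $K$ be the result followed by its mirror image. It has balanced $\kappa x\to\kappa x$ tracks. Their heights are at least $\kappa/4$ in absolute value at all forks and joins, and also after the first edge.

To remove the counter $x_1$, pass to $V[K]$ and replace each change of $x_1$ by an additional bend $\pm\kappa$. Changes of the other counters stay at the ends of the copies of $K$.

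A vertex testing $x_1>h$ is treated as follows. In the copies of $K$ that leave it, put the pair for $h$ first, and move the vertex forward by one edge. For a fork, the two identical first edges become one edge preceding it. For a join, each input receives its own copy of the first edge. The moved vertex tests $y\ge0$, which at that point is equivalent to $x_1>h$.

Lemma 2, applied edge by edge, now lifts the runs. The factor between the two edge lengths depends only on $x_1$ and equals $(16J+12x_1+4p+6)(1+O(\varepsilon^2))$. The new range is $O(\varepsilon\kappa J^2)$, and the condition on tilts at the remaining counter forks still holds. Repeating this $r$ times proves the claim.

**Step 3: programs.** A *program* is a counter circuit with zero labels whose forks and joins test only counters. It may have several inputs and outputs. Reversing its edges and its increments gives the inverse program.

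Consider a cycle with a join testing $u>\frac12$ and a fork testing $x>\frac12$, on which $x$ decreases by $1$ and $u$ increases by $1$. If $u$ is initially $0$, it repeats a given subprogram $x$ times, and the inverse of the empty cycle then restores $x$ and $u$. If the fork tests $u$ instead, a similar cycle loads a constant into $u$.

A fork and a join with the same test load the truth value of $x>h$. To add $1$ to $z$ modulo $N$, test $z>N-\frac32$, unload the constant $N-1$ on one branch, increase $z$ on the other, and join the branches by the test $z>\frac12$.

The bit $w_x$ is loaded into $u$ by a *ladder* with $N$ cells. Cell $i$ has a fork $f_i$ and a join $j_i$, both testing $x>\frac12$; in the last cell these vertices are plain. The edge $f_i\to j_i$ is marked $-$ and adds $w_i$ to $u$. The edge $f_i\to f_{i+1}$ decreases $x$, and the edge $j_{i+1}\to j_i$ increases it.

Now take a fixed expression built from counters, constants, tests, bits of the tape, arithmetic modulo $N$, and sums over $0\le u<x$. By induction on the expression, some program adds its value to another counter: compute the subexpressions in fresh counters, use them, and erase them by the inverse programs. This program works for all values of the arguments, takes at most $N^C$ steps, and uses a bounded number of counters and ladders.

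In particular, programs can read the *table* whose entries are
$$\sum_{v<g^3}w_{ug^3+v},\qquad 0\le u<g^3.$$
By choosing $w$ we can give these entries any integer values between $0$ and $g^3$.

The vertices of an elementary circuit have $2d+4$ *types*: entrance, fork, join, and plain with incoming bend $\beta\in B$. Number the outputs of all types consecutively from $0$, and likewise the inputs.

Suppose that the vertices of an elementary circuit $X$ have distinct names $(i,a)$, where $0\le i<N$ and $0\le a<g$, and that the entrance is $(0,0)$. We call $i$ the *block* of the vertex. The tail and the head of an edge are then described by triples $(i,a,\pi)$ and $(i',a',\pi')$, where $\pi$ and $\pi'$ are the numbers of the output and the input.

The *class* of $i$ records $w_{i-1},w_i,w_{i+1}$ (indices modulo $N$) and which of $0,1,N-2,N-1$, if any, equals $i$. There are at most $40$ classes. We say that $w$ *describes* $X$ if:

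- $|i'-i|\le1$ for every edge;
- $(i'-i+1,a',\pi')$ is a function of $a$, $\pi$ and the class of $i$;
- $(i-i'+1,a,\pi)$ is a function of $a'$, $\pi'$ and the class of $i'$;
- these six scalar functions are listed, in lexicographic order of their arguments, in the first $240g^2$ entries of the table.

There is then a program that replaces the tail of an edge by its head. It computes the head in fresh counters, erases the tail by computing it from the head, and moves the head into place. The program depends on $w$ only through its ladders. On a triple that is not a tail it still terminates, though it may leave auxiliary counters nonzero.

**Step 4: the interpreter.** We construct a counter circuit $V$ that simulates every elementary circuit described by $w$. It has one *shared vertex* of each type. The shared fork and join test $y\ge0$, and the shared entrance is the entrance of $V$.

A chain of counter forks converts a counter $\pi$ into a choice of a branch: leave the chain if $\pi=0$, and otherwise decrease $\pi$ and continue. The last branch accepts all remaining values.

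Let $R_1$ be the inverse of such a chain. It leads from the outputs of the shared vertices to a single output, and loads the number $\pi$. Let $R_2$ be the program that replaces the tail by the head, followed by such a chain leading to the inputs of the shared vertices.

The concatenation of $R_1$ and $R_2$ follows the edges of $X$ correctly. However, its length depends on the triple $u=(i,a,\pi)$, and we need all lengths to be exactly equal.

Replace each edge of every program by two edges, with the increment between them. A step from $x$ to $x'$ then has length $\ell(x)+\ell(x')$, and so does its inverse. The *slow* version of a program uses four edges, again with the increment in the middle, and is exactly twice as long.

For $u\in(\mathbb Z/N)^3$, let $\tau(u)$ be the length of the passage of $R_1$ ending at $u$ plus that of the passage of $R_2$ starting at $u$. The *idle program* performs $R_1^{-1},R_1,R_2,R_2^{-1}$ in this order, with the corresponding terminals connected directly. It leaves every $u$ unchanged and has length $2\tau(u)$.

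Put $n=N^3$, and let $u\mapsto u+1$ be the cyclic lexicographic successor on $(\mathbb Z/N)^3$. Let $\kappa_0=N^C$ with $C$ large. Between the outputs and the inputs of the shared vertices, $V$ consists of four consecutive parts.

1. The slow version of $R_1$.
2. A cycle containing, in order: a join with threshold $\kappa_0/2$; an edge of tilt $\kappa_0$; the program $u\mapsto u+1$; a fork with threshold $(n-\frac12)\kappa_0$; the idle program. The cycle is entered by the input $-$ of the join and left by the output $+$ of the fork.
3. A cycle containing, in order: a join with threshold $(n-\frac12)\kappa_0$; an edge of tilt $-\kappa_0$; the program $u\mapsto u+1$; a fork with threshold $\kappa_0/2$. It is entered by $+$ and left by $-$.
4. The slow version of $R_2$. The last edge entering the shared plain vertex of type $\beta$ is given the bend $\beta$.

Here a threshold $h$ is implemented by separate edges, of tilt $-h$ on all inputs and $+h$ on all outputs of the vertex. The tilts are rounded so that opposite numbers stay opposite.

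Consider a run of $\varepsilon X$ of range at most $\varepsilon g$. The number of edges in $n$ rounds of the two cycles, and in parts 1 and 4, is bounded by a fixed power of $N$. So for a large enough $\kappa_0$, the simulated height and slope are negligible in the tests of the cycles. The variation of $\ell(x)$ is negligible too, since $nN^{-4}=1/N$.

Therefore each cycle makes exactly $n$ increments, passes through all values of $u$, and returns to the initial value $u_0$. The idle program is executed once for each $u\ne u_0$. Together with parts 1 and 4, it contributes the length
$$2\tau(u_0)+\sum_{u\ne u_0}2\tau(u),$$
which does not depend on $u_0$.

Every other operation of the two cycles is performed once for each value of $u$. The tilted edges occur in pairs with opposite tilts and equal lengths.

Consequently, every passage between shared vertices changes the height by exactly $\Lambda_2\sin s$, with one and the same $\Lambda_2\ge1$. It adds $\varepsilon\beta$ to the slope, and it replaces the name of the vertex by the name of the next one. The heights at the shared fork and join equal the simulated heights, so the sign conditions agree.

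Thus, if $w$ describes $X$, every run of $\varepsilon X$ with edge length $\Lambda_2$ and range at most $\varepsilon g$ lifts to a run of $\varepsilon V$ with range at most $\varepsilon Q^C$. Let $U$ be obtained from $V$ by Step 2. The run lifts further to $\varepsilon U$, with edge length $1$ and range at most $\varepsilon Q^A$, provided that the absolute constant $A$ is large enough.

**Step 5: the choice of the tape.** Each label of $U$ is a sum of a bounded number of terms. Each term either lies in $B$ or is $\theta^{-A}$ times a number of cost at most $dQ$. Since $\lambda=\theta^t$ with $A\le t<d$, fact (B) shows that the labels of $\lambda U$ are simple.

Divide $U$ into blocks. For $i\ge1$, block $i$ consists of the parts arising from the $i$th cells of all ladders. Block $0$ contains everything else.

Edges connect only equal or adjacent blocks. The size of a block and the number of different labels are bounded in terms of $d$ alone. The graph of $U$ does not depend on $w$, and the labels in a block depend only on its class.

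Form $H=D\cdot(\lambda U)[G]$, putting $D$ in block $0$. Form the elementary circuit $X$ by Step 1, choosing the walks for all pairs of labels that can occur for any tape. There are at most $Q^8$ such pairs, of cost at most $2Q^4$. Whenever an edge is replaced, assign the new vertices to the block of its tail.

Each block of $X$ has at most $Q^8\cdot Q^{27}<g$ vertices. Name them in the same way in all blocks of the same class, giving the entrance the name $(0,0)$.

The edges leaving and entering a block are now given by six functions as in Step 3. *These functions do not depend on $w$*, because the relevant bits of $w$ are among their arguments. Choose $w$ so that its table lists them. Then $w$ describes $X$.

Steps 1 and 4 now give the assertion, with $\Lambda=\Lambda_1\Lambda_2$. This proves Proposition 3 and completes the proof of Theorem 1. ∎

We close with three open questions.

1. Can a convex polygon trap a parallel beam?
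2. What is the least number of sides of a trap? How many rationally independent angles must it have?
3. Is there a trap whose vertices have rational, or at least algebraic, coordinates?
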